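\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,a4wide,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\inner}[1]{\langle#1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathcal{A}}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\Sp}{\mathbb{S}}

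\begin{document}

\title[The non-self-adjoint anisotropic Calder\'on problem]{Generic uniqueness and complex changes of variables in the non-self-adjoint anisotropic Calder\'on problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the partial data Calder\'on problem in dimension $d\geq3$ for smooth complex admittivities whose conductivity and permittivity are unrelated positive definite matrix fields. We prove that a generic admittivity is determined up to a diffeomorphism by its local Neumann-to-Dirichlet map, among all smooth admittivities that agree with it near the boundary.

Genericity cannot be dropped. Every real-analytic admittivity has invisible smooth perturbations that come from no diffeomorphism, and they are obtained by deforming the domain into $\C^d$. We show that such complex changes of variables account for all invisible perturbations of a constant admittivity, and for all small invisible perturbations of a real-analytic one. No definiteness condition is imposed.
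\end{abstract}
\maketitle

\noindent Keywords: anisotropic Calder\'on problem, complex admittivity, partial data, invisible inclusions.

\noindent 2020 Mathematics Subject Classification: 35R30, 35J25, 35B60.

\tableofcontents

\section{Introduction}

At a fixed frequency $\omega>0$, the electric potential in a body $\Omega\subset\R^d$ with conductivity $\sigma$ and permittivity $\varepsilon$ satisfies
\[
-\nabla\cdot(A\nabla u)=0\text{ in }\Omega,\qquad A=\sigma+\I\omega\varepsilon .
\]
The anisotropic Calder\'on problem asks how much of the matrix-valued \emph{admittivity} $A$ is determined by a local Neumann-to-Dirichlet (ND) map $\Lambda(A)$. One obstruction is classical. If a diffeomorphism $\Phi$ of $\overline\Omega$ is the identity near $\partial\Omega$, then the pull-back
\begin{equation}\label{eq:pull}
\Phi^*A=\det(\D\Phi)\,\D\Phi^{-1}(A\circ\Phi)\,\D\Phi^{-\T}
\end{equation}
has the same ND map as $A$. For smooth \emph{real} coefficients and $d\geq3$, the recent preprint \cite{OAI} shows that there is no other obstruction.

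When $\sigma$ and $\varepsilon$ are not proportional, the equation has no underlying Riemannian metric and much less is known. Garde, Johansson, and Zacharopoulos developed monotonicity inequalities and localized potentials for such coefficients in \cite{GJZ}. They reconstruct the outer shape of an inclusion under a definiteness condition, in the self-adjoint case in \cite{GJZ} and in the non-self-adjoint case in \cite{GJZ2}. In the latter paper they point out that no general description of the non-uniqueness is available for non-self-adjoint coefficients.

This paper addresses that question. For $d\geq3$ we prove that there is a residual set of smooth admittivities $A_0$ such that, for \emph{every} smooth admittivity $A$ equal to $A_0$ near $\partial\Omega$,
\begin{equation}\label{eq:conj}
\Lambda(A)=\Lambda(A_0)\quad\Rightarrow\quad A=\Phi^*A_0\text{ for a diffeomorphism }\Phi\text{ of }\overline\Omega .
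\end{equation}
In contrast with the real case, \eqref{eq:conj} also fails for a dense set of $A_0$. Indeed, for real-analytic $A_0$ the formula \eqref{eq:pull} makes sense for maps $\Phi\colon\overline\Omega\to\C^d$, and these preserve the ND map too.

\subsection{Overview of the main results}

Generic uniqueness is Theorem~\ref{thm:generic}, and the counterexamples are Theorem~\ref{thm:counter}. Theorem~\ref{thm:class} says that complex changes of variables are the only obstruction at a constant admittivity, and locally the only obstruction at a real-analytic admittivity.

Both positive results rest on a continuation principle (Theorem~\ref{thm:local}): if $A$ is a complex pull-back of an analytic coefficient on a ball, and the fundamental solutions match there, then this persists across the boundary of the ball. To pass from analytic to generic coefficients, we add a rapid oscillation that is tiny on $\R^d$ but has large curvature a short distance into $\C^d$. This confines $\Phi$ to a thin neighborhood of the real domain, and a category argument finishes the proof.

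\subsection{Earlier results and methods}

For real conductivities, the obstruction \eqref{eq:pull} was shown to be the only one in the plane in \cite{Syl,ALP}, and for real-analytic coefficients and $d\geq3$ in \cite{LeeU,LasU}. Rigidity near Euclidean and conformally Euclidean metrics is proved in \cite{Lin,MS}, and the general smooth case is treated in \cite{OAI}.

The outline of our continuation argument is taken from \cite{OAI}. That work continues a mixed Green function, uses it to transfer solutions through shrinking spheres, estimates the transfer by comparing raising and lowering operators on spherical harmonics, and closes a bootstrap. The continuation of separately harmonic functions by doubly orthogonal bases is older \cite{Zer}; see also \cite{CJLT}. The arguments of \cite{OAI,CJLT} concern real principal symbols, and we use none of their results.

Two steps are different here. The first localization of the transfer (Section~\ref{sec:thin}) uses a plurisubharmonic indicator function and a convexity property that follows from the positivity of both $\sigma$ and $\varepsilon$. Moreover, the shrinking spheres have complex centers and are tilted into $\C^d$, which requires the estimate of Section~\ref{sec:estimate} for complex symbols.

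The idea behind the counterexamples is not new. It is complex scaling \cite{SZ}, also known through perfectly matched layers \cite{CW} and complex transformation optics \cite{Cas}. The main work of the paper is the converse.

\subsection{Notation}

The dot product on $\C^d$ is bilinear, $\abs{\,\cdot\,}$ is the Hermitian norm, and $A:H=\sum A^{jk}H_{jk}$. We write $x=(x',x_d)$ and $L_A=\nabla\cdot(A\nabla\,\cdot\,)$. An \emph{$A$-solution} is a solution of $L_Au=0$. Positive constants $c$ and $C$ may change between occurrences.

\section{The forward problem}\label{sec:forward}

Let $d\geq3$, let $\Omega\subset\R^d$ be a bounded domain with smooth connected boundary, and let $\Gamma\subseteq\partial\Omega$ be open and non-empty. We put $\Omega_\delta=\{x\in\Omega\mid\dist(x,\partial\Omega)>\delta\}$, with $\delta$ always so small that $\Omega\setminus\overline{\Omega_\delta}$ is a collar. The class of admittivities is
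\[
\Ad=\{\,A\in C^\infty(\overline\Omega)^{d\times d}\mid A=A^\T,\ \re A>0,\ \im A>0\text{ on }\overline\Omega\,\}.
\]
It is an open subset of a Fr\'echet space, and thus a Baire space. Constant factors play no role, so a real conductivity $\sigma$ is represented by $(1+\I)\sigma$.

Our arguments use only finitely many derivatives of the unknown coefficient, and their number depends only on $d$. We fix a sufficiently large $k=k(d)$ and define $\Ad^k$ as $\Ad$, with $C^k$ in place of $C^\infty$. A function is called \emph{regular} if it is $C^k$ up to a loss of derivatives independent of $k$.

For $f\in L^2(\Gamma)$ of mean zero, let $u_f^A$ be the $A$-solution with current $f$ on $\Gamma$, no current on $\partial\Omega\setminus\Gamma$, and mean zero on $\Gamma$. The local ND map is $\Lambda(A)f=u_f^A|_\Gamma$. We denote the Dirichlet Green function of $L_A$ by $G^A$.

If $A_0$ is holomorphic near the range of a regular map $\Phi$ into $\C^d$, and $\D\Phi$ is invertible, we define $\Phi^*A_0$ by \eqref{eq:pull}. For holomorphic $u$, the chain rule and Piola's identity give
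\begin{equation}\label{eq:chain}
L_{\Phi^*A_0}(u\circ\Phi)=\det(\D\Phi)\,(L_{A_0}u)\circ\Phi,\qquad \det\Phi^*A_0=\det(\D\Phi)^{d-2}\det(A_0\circ\Phi).
\end{equation}

Let $a$ be a symmetric matrix with $\re a>0$. For linearly independent $\xi,n\in\R^d$, the two roots $\mu$ of $a(\I\xi+\mu n)\cdot(\I\xi+\mu n)=0$ have real parts of opposite signs, as is seen by deforming $a$ to $I$. Therefore
\begin{equation}\label{eq:simple}
\eta\neq0,\quad a\eta\cdot\eta=0,\quad\re\eta\in\R n\qquad\text{imply}\qquad\re\eta\neq0,\quad a\eta\cdot n\neq0 .
\end{equation}
Consequently, H\"ormander's Carleman estimate \cite[Chapter~VIII]{Hor} holds for $L_A$ with the weight $e^{K\psi}$, whenever $\nabla\psi\neq0$ and $K$ is large. We use three standard consequences.
\begin{itemize}
\item The unique continuation principle (UCP) holds, from open sets and from Cauchy data. It also applies to functions of $(x,y)$ that solve such an equation in each variable, since they solve the sum of the equations.
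\item If $E$ is a ball and $E,D'\Subset D$ with $D$ connected, then solutions in $D$ satisfy
\begin{equation}\label{eq:three}
\sup_{D'}\abs{u}\leq C\norm{u}_{L^2(E)}^\theta\norm{u}_{L^2(D)}^{1-\theta}
\end{equation}
for some $\theta\in(0,1)$. Any $\theta<1$ is admissible if $D'$ lies in a sufficiently small neighborhood of $\overline E$. The constants are uniform for bounded, uniformly elliptic families of coefficients.
\item Runge approximation holds \cite{Mal}. In particular, modulo constants, the $u_f^A$ approximate all solutions defined near a compact subset of $\Omega$ with connected complement.
\end{itemize}
Local solutions realize every second-order jet allowed by the equation. By Runge approximation, the first and second derivatives of the $u_f^A$ at an interior point therefore satisfy no other linear relation. Moreover, for each compact subset of $\Omega$, finitely many $u_f^A$ form an \emph{embedding}. By this we mean an injective map whose $d$ partial derivatives are linearly independent over $\C$.

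\begin{lemma}\label{lem:collar}
Let $A,A_0\in\Ad^k$ agree outside $\Omega_\delta$, and let $\Lambda(A)=\Lambda(A_0)$. Then every $A_0$-solution near $\overline{\Omega_\delta}$ agrees outside $\overline{\Omega_\delta}$ with an $A$-solution. In particular, $u_f^A=u_f^{A_0}$ and $G^A=G^{A_0}$ when all variables lie in $\Omega\setminus\overline{\Omega_\delta}$.
\end{lemma}
\begin{proof}
Given $u$, solve $L_Aw=\nabla\cdot((A_0-A)\nabla u)$ with zero Neumann data and mean zero on $\Gamma$. For $u=u_f^{A_0}$ we have $w=u_f^A-u_f^{A_0}$, which vanishes in the collar by the UCP. By Runge approximation, $w$ vanishes there for every $u$. The required solution is $u+w$.
\end{proof}

\section{Uniqueness and non-uniqueness of anisotropic admittivities}\label{sec:main}

We call $A$ an \emph{invisible perturbation} of $A_0$ if $A=A_0$ near $\partial\Omega$ and $\Lambda(A)=\Lambda(A_0)$.

\begin{theorem}\label{thm:generic}
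There is a dense $G_\delta$ set $\mathcal G\subset\Ad$ with the following property. If $A_0\in\mathcal G$, then $A\in\Ad$ is an invisible perturbation of $A_0$ if and only if $A=\Phi^*A_0$ for a smooth diffeomorphism $\Phi$ of $\overline\Omega$ that is the identity near $\partial\Omega$.
\end{theorem}
\begin{proof}
See Section~\ref{sec:generic}.
\end{proof}

\begin{theorem}\label{thm:counter}
Let $A_0\in\Ad$ be real-analytic near $\overline D$ for an open set $D\Subset\Omega$. If $X\in C_c^\infty(D;\C^d)$ is sufficiently small in $C^1$, then $A=(\id+X)^*A_0$ belongs to $\Ad$ and is an invisible perturbation of $A_0$. If $\im X\not\equiv0$, then $A$ is not the pull-back of $A_0$ by any diffeomorphism of $\overline\Omega$ that fixes $\Gamma$ pointwise.
\end{theorem}

\begin{theorem}\label{thm:class}
Let $A,A_0\in\Ad$.
\begin{enumerate}[\rm(i)]
\item Let $A_0$ be constant. Then $A$ is an invisible perturbation of $A_0$ if and only if $A=\Phi^*A_0$ for a smooth $\Phi\colon\overline\Omega\to\C^d$ that has invertible $\D\Phi$ and is the identity near $\partial\Omega$.
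\item Let $A_0$ be real-analytic on $\overline\Omega$ and fix $\delta$. If $A=A_0$ outside $\Omega_\delta$, $\Lambda(A)=\Lambda(A_0)$, and $\norm{A-A_0}_{C^1}$ is sufficiently small, then $A=\Phi^*A_0$ for such a map $\Phi$. Moreover, $\Phi\to\id$ in $C^1$ as $\norm{A-A_0}_{C^1}\to0$.
\end{enumerate}
\end{theorem}
\begin{proof}[Proof of Theorems~\ref{thm:counter} and~\ref{thm:class}]
See Section~\ref{sec:class}.
\end{proof}

\begin{remark}
The coefficient $A$ is never assumed to be analytic or generic. In Theorems~\ref{thm:generic} and~\ref{thm:class}(i) it need not be close to $A_0$. As in \cite{GJZ}, the perturbation is supported away from $\partial\Omega$, although it may come arbitrarily close. We do not classify the invisible perturbations of a non-analytic $A_0\notin\mathcal G$.
\end{remark}

\section{Continuation of a complex change of variables}\label{sec:local}

A \emph{fundamental solution} for $A$ in an open set $V$ is a distribution $G$ on $V\times V$ with $L_{A,x}G=L_{A,y}G=\delta(x-y)$. Comparison with a parametrix shows that, locally, $\abs{G(x,y)}\leq C\abs{x-y}^{2-d}$.

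\begin{theorem}\label{thm:local}
Let $B\subset\R^d$ be an open ball and $V$ a neighborhood of $p\in\partial B$. Let $\Phi\colon V\to\C^d$ be regular with invertible $\D\Phi$, and let $A_0$ be symmetric and holomorphic near $\Phi(V)$. Let $A$ be regular and symmetric in $V$, with $\re A>0$ and $\im A>0$. Assume that
\begin{enumerate}[\rm(i)]
\item $A=\Phi^*A_0$ in $B\cap V$,
\item there are fundamental solutions $G$ for $A$ and $\widetilde G$ for $\Phi^*A_0$ in $V$ that agree on $(B\cap V)^2$.
\end{enumerate}
Then $A=\Psi^*A_0$ near $p$, for a regular map $\Psi$ that equals $\Phi$ in $B$.
\end{theorem}

The proof is completed in Section~\ref{sec:localproof}. We may assume that $p=0$ and that the outer normal of $B$ at $0$ is $e_d$. After a holomorphic change of the variable $w\in\C^d$, we may also assume that $\Phi(0)=0$, that $\D\Phi(0)=I$, and that the coordinates $w_j$ are $A_0$-solutions. The last property uses the Cauchy--Kovalevskaya theorem. Then $L_{A_0}u=A_0:\nabla^2u$. We write $\widetilde A=\Phi^*A_0$ and $t(y)=\dist(y,B)$.

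We first continue $\widetilde A$-solutions out of $B$ as $A$-solutions. In the next lemma, ``solution'' refers to one equation in $x$ and one in $y$, taken from a bounded and uniformly elliptic family.

\begin{lemma}\label{lem:cross}
Let $E\Subset D'\Subset D$ be bounded domains, with $E$ a ball. Let $B'$ be a ball of radius at least $1$ with $0\in\partial B'$. Let $K(x,y)$ be a solution in each variable, with $\abs K\leq1$, on
\[
\bigl(E\times B(0,\tfrac14)\bigr)\cup\bigl(D\times(B'\cap B(0,\tfrac14))\bigr).
\]
Then there is a solution in each variable on $D'\times B(0,c)$, bounded by $C$, that agrees with $K$ when $x\in E$ or $y\in B'$.
\end{lemma}
\begin{proof}
Restriction to $E$ is an injective compact operator on the $L^2(D)$-solutions. By iterating the Caccioppoli inequality, its singular values $s_j$ decay faster than any power of $j$. Let $(u_j)$ be an orthonormal basis of singular vectors and put
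\[
v_j(y)=s_j^{-2}\int_EK(x,y)\overline{u_j(x)}\,\di x .
\]
These are solutions in $B(0,\frac14)$, bounded by $C/s_j$. For $y\in B'$ they are the coefficients of $K(\cdot,y)$ in the basis $(u_j)$, and hence bounded by $C$. By \eqref{eq:three}, $\abs{u_j}\leq Cs_j^\theta$ on $D'$ for some $\theta>0$, and $\abs{v_j}\leq Cs_j^{-\theta/2}$ on $B(0,c)$ if $c$ is small. Thus $\sum u_j(x)v_j(y)$ converges uniformly. It equals $K$ for $y\in B'$, and then for $x\in E$ by the UCP.
\end{proof}

\begin{proposition}\label{prop:T}
Let $q\in\partial B$ be near $0$ and let $R$ be small. For every $\widetilde A$-solution $u$ in $B(q,R)$ there is a unique $A$-solution $Tu$ in $B(q,cR)$ that equals $u$ in $B$, and $\sup\abs{Tu}\leq C\sup\abs u$. If $t(y)>0$ and $u$ is defined in $B(y,Ct(y))$, then
\begin{equation}\label{eq:wall}
\abs{Tu(y)}\leq C\sup\{\,\abs{u(x)}\mid\abs{x-y}<Ct(y),\ t(x)\geq ct(y)\,\}.
\end{equation}
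\end{proposition}
\begin{proof}
Uniqueness follows from the UCP, so $Tu$ does not depend on $q$ or $R$. Rescale $B(q,R)$ to the unit ball. Apply Lemma~\ref{lem:cross} with $D=\{\frac12<\abs x<1\}$, a slightly smaller annulus $D'$, and $E\subset B$. We take $K=G$ for $x\in E$ and $K=\widetilde G$ for $y\in B$. Let $\chi$ equal $1$ inside the annulus and $0$ outside it, with $\nabla\chi$ supported in $D'$. Then
\begin{equation}\label{eq:T}
Tu(y)=\int K(x,y)\,L_{\widetilde A}(\chi u)(x)\,\di x
\end{equation}
has the required properties. All constants are uniform under the rescaling.

For \eqref{eq:wall}, let $t=t(y)$, let $q\in\partial B$ be nearest to $y$, and take $R=2t/c$. By the UCP, $K(\cdot,y)=G(\cdot,y)$ on the part of the annulus in $B$. For $q'\in\partial B\cap B(q,R)$, apply Lemma~\ref{lem:cross} at scale $t$ with the variables interchanged. Now $x$ is near $q'$, and the second variable ranges over $B(q,2R)\setminus\overline{B(q',t/2)}$. It follows that $G(\cdot,y)|_B$ continues to $B(q',c't)$ as an $\widetilde A$-solution bounded by $Ct^{2-d}$.

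By the UCP, these continuations agree with each other and with $K(\cdot,y)$ in a layer $\{t(x)<c''t\}$. Green's identity therefore allows us to multiply $\chi$ in \eqref{eq:T} by a cutoff that is $0$ for $t(x)\leq c''t/3$ and $1$ for $t(x)\geq2c''t/3$. Interior estimates give \eqref{eq:wall}.
\end{proof}

For a holomorphic $A_0$-solution $u$, we abbreviate $T(u\circ\Phi)$ to $Tu$.

\section{Localization of the transfer operator}\label{sec:thin}

By Proposition~\ref{prop:T}, the value $Tu(y)$ is controlled by $u$ within a distance $Ct(y)$. We now make this constant arbitrarily small.

\begin{proposition}\label{prop:thin}
For every $\delta>0$ there are $C_\delta$ and a neighborhood of $0$ in which, whenever $t(y)>0$,
\[
\abs{Tu(y)}\leq C_\delta\sup\{\,\abs{u(w)}\mid w\in\C^d,\ \abs{w-\Phi(y)}\leq\delta t(y)\,\}
\]
for all $A_0$-solutions $u$ that are holomorphic in $\abs{w-\Phi(y)}<Ct(y)$.
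\end{proposition}

We need three lemmas. Let $a=A(0)=A_0(0)$. For $\xi$ in a conic complex neighborhood of $\R^{d-1}\setminus\{0\}$, let $\zeta_\pm(\xi)=(\I\xi,\mu_\pm(\xi))$ solve $a\zeta\cdot\zeta=0$ with $\pm\re\mu_\pm>0$. For real $\xi$ we put $\rho_\pm(\xi)=\pm\re\mu_\pm(\xi)$.

\begin{lemma}\label{lem:convex}
For non-zero real $\xi$ and $\widetilde\xi$ we have $\nabla\rho_\pm(\widetilde\xi)\cdot\xi\leq\rho_\pm(\xi)$. Equality holds only if $\widetilde\xi$ is a positive multiple of $\xi$.
\end{lemma}
\begin{proof}
The functions $\rho_\pm$ are homogeneous of degree one. It suffices to prove that $\partial_e^2\rho_\pm(\xi)>0$ when $e\in\R^{d-1}$ is not parallel to $\xi$. Let $a'$ be the Schur complement of $a^{dd}$ in $a$. Up to a linear function, $\pm\mu_\pm$ equals $(a'\xi\cdot\xi/a^{dd})^{1/2}$. Hence
\[
\pm\partial_e^2\mu_\pm=\frac{p_3}{\sqrt{p_1}\sqrt{p_2}},\qquad p_1=a^{dd},\quad p_2=a'\xi\cdot\xi,\quad p_3=a'e\cdot e-\frac{(a'\xi\cdot e)^2}{a'\xi\cdot\xi}.
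\]
The $p_j$ are the pivots of $a$ in the real basis $e_d,\xi,e$. Each pivot has the form $av\cdot\overline v$ with $v\neq0$, so its argument lies in $(0,\pi/2)$. The quotient thus has argument in $(-\pi/2,\pi/2)$.
\end{proof}

For $z$ near $0$ and $\xi\in\C^{d-1}$, let $c_0(w;z,\xi)$ and $c_1(w;z,\xi)$ be the holomorphic $A_0$-solutions with Cauchy data $(e^{\I\xi\cdot(w'-z')},0)$ and $(0,e^{\I\xi\cdot(w'-z')})$ on the plane $w_d=z_d$.

\begin{lemma}\label{lem:split}
Let $z,w$ be near $0$, let $\xi$ be near a compact subset of $\R^{d-1}\setminus\{0\}$, and let $\lambda\geq1$. Then $\lambda^jc_j(w;z,\lambda\xi)=u_++u_-$, where $u_\pm$ are $A_0$-solutions, holomorphic in $(w,\xi)$, and
\[
\abs{u_\pm}\leq C\exp\Bigl(\lambda\bigl[\re(\zeta_\pm(\xi)\cdot(w-z))+C(\abs z+\abs w)\abs{w-z}\bigr]\Bigr).
\]
\end{lemma}
\begin{proof}
Let $\phi_\pm$ be the two solutions of the eikonal equation that equal $\I\xi\cdot(w'-z')$ on $w_d=z_d$. Replace the exponential in the Cauchy data by $(s-\I\xi\cdot(w'-z'))^{-1}$. By Hamada's theorem for simple characteristics \cite{Ham}, with $(s,z,\xi)$ as additional variables, the resulting solution has the form
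\[
U=U_++U_-+U_0,\qquad U_\pm=\frac{f_\pm}{s-\phi_\pm}+g_\pm\log(s-\phi_\pm),
\]
with $f_\pm,g_\pm,U_0$ holomorphic. No higher poles occur, and $f_\pm=0$ if $j=1$, because the leading coefficients of such poles would solve homogeneous transport equations with zero data.

The surfaces $s=\phi_\pm$ are distinct, so each $L_{A_0}U_\pm$ is holomorphic. Fix a small $s_0>0$ and let $\abs{w-z}\ll s_0$. Integrate $(2\pi\I)^{-1}\lambda^je^{\lambda s}U_\pm$ over the circle $\abs s=s_0$, cut at $-s_0$. This gives exact solutions $u_\pm$ with sum $\lambda^jc_j$. The bound follows by collapsing the contour to the segment from $-s_0$ to $\phi_\pm$.
\end{proof}

\begin{lemma}\label{lem:levi}
Let $A_\nu\to a$ in the regular topology and let $\lambda_\nu\to\infty$. Let $U_\nu(x,\xi)$ be $A_\nu$-solutions in $x$ that are holomorphic in $\xi$, near $(0,\xi_0)$. Let $W(x,\xi)=n(\xi)\cdot x+S(\xi)$ be real and smooth, with $n(\xi_0)\neq0$. Assume that
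\[
\abs{U_\nu}\leq e^{\lambda_\nu(W+o(1))}\text{ uniformly},\qquad\abs{U_\nu(0,\xi_\nu)}\geq e^{\lambda_\nu(S(\xi_0)-o(1))}\text{ for some }\xi_\nu\to\xi_0 .
\]
Then some $\eta\in\C^d$ satisfies $a\eta\cdot\eta=0$, $\re\eta=n(\xi_0)$, and $a\eta\cdot\partial_{\xi_j}n(\xi_0)=0$ for all $j$. Here $\partial_{\xi_j}$ is the holomorphic derivative.
\end{lemma}
\begin{proof}
Suppose not. Put $P=\lambda^{-2}e^{-\lambda W}L_ae^{\lambda W}$ and $Q_j=\lambda^{-1}e^{-\lambda W}\partial_{\bar\xi_j}e^{\lambda W}$. Over $(0,\xi_0)$, their joint semiclassical characteristic set is compact. It is parametrized by the $\eta$ with $a\eta\cdot\eta=0$ and $\re\eta=n(\xi_0)$. Choose compactly supported Fourier multipliers $m_j$ that equal $-\gamma\,a\eta\cdot\partial_{\xi_j}n(\xi_0)$ on this set, and let $Q=P+\sum m_jQ_j$. On the characteristic set, the principal symbol of $\lambda[Q^*,Q]$ is
\[
-2W''(v,\overline v)=8\gamma\sum_j\abs{a\eta\cdot\partial_{\xi_j}n}^2+O(\gamma^2),\qquad v=2a\eta\cdot\partial_x+\sum_jm_j\partial_{\bar\xi_j}.
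\]
This is positive for small $\gamma>0$. G\aa rding's inequality near the characteristic set, and ellipticity of the system elsewhere, yield
\[
\lambda^{-1}\norm g^2\leq C\Bigl(\norm{Pg}^2+\sum_j\norm{Q_jg}^2\Bigr)
\]
for $g$ supported near $(0,\xi_0)$. The estimate persists for $A_\nu$ and for $W_\epsilon=W+\epsilon(\abs x^2+\abs{\xi-\xi_0}^2)$, if $\nu$ is large and $\epsilon$ is small. Apply it to $g=\chi e^{-\lambda_\nu W_\epsilon}U_\nu$, where $\chi=1$ near $(0,\xi_0)$. The right-hand side is exponentially small. By interior estimates, this contradicts the lower bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
\emph{Step 1: the indicator.} For $t=t(y)>0$, define the entire $\C^2$-valued function
\[
F_y(\xi)=\Bigl(t^{-j}\,T\bigl[c_j(\,\cdot\,;\Phi(y),\xi/t)\bigr](y)\Bigr)_{j=0,1}.
\]
Let $u$ be a holomorphic solution. Write its Cauchy data $(u,t\partial_du)$ on the plane $w_d=\Phi_d(y)$ as $e^{\I\xi\cdot v}\sum g_\alpha v^\alpha$, where $v=(w'-\Phi(y)')/t$. By Proposition~\ref{prop:T} and the Cauchy--Kovalevskaya estimate, $\abs{Tu(y)}$ is bounded by the supremum of these data over $\abs v\leq C$. Hence
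\begin{equation}\label{eq:taylor}
\abs{\partial^\alpha F_y(\xi)}\leq C^{1+\abs\alpha}e^{C\abs\xi},\qquad Tu(y)=\sum_\alpha g_\alpha\cdot(-\I\partial)^\alpha F_y(\xi).
\end{equation}
Define
\[
h(\xi)=\limsup_{y\to0,\ \lambda\to\infty,\ \widetilde\xi\to\xi}\lambda^{-1}\log^+\abs{F_y(\lambda\widetilde\xi)}.
\]
This function is plurisubharmonic and positively homogeneous of degree one, and $0\leq h\leq C\abs\xi$. It suffices to prove that $h=0$. In that case $\abs{F_y(\xi)}\leq C_\delta e^{\delta\abs\xi}$ for $y$ near $0$. Thus $\abs{\partial^\alpha F_y(0)}\leq C_\delta(C\delta)^{\abs\alpha}$, and \eqref{eq:taylor} with $\xi=0$ gives the proposition.

\emph{Step 2: contact from above.} Let $\xi_0$ be close to a fixed compact subset of $\R^{d-1}\setminus\{0\}$. Suppose that $S$ is smooth, $S\geq h$ near $\xi_0$, and $S(\xi_0)=h(\xi_0)>0$. Choose $y_\nu,\lambda_\nu,\xi_\nu$ that realize $h(\xi_0)$, and put $t_\nu=t(y_\nu)$. Apply Lemma~\ref{lem:split} with $z=\Phi(y_\nu)$ and parameter $\lambda_\nu/t_\nu$, and let
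\[
U_\nu(x,\xi)=Tu_\pm(y_\nu+t_\nu x),\qquad\abs x<\tfrac12 .
\]
Along a subsequence, one choice of $j$ and of the sign satisfies the lower bound in Lemma~\ref{lem:levi}. If the sign is negative, then \eqref{eq:wall} gives
\begin{equation}\label{eq:minus}
S(\xi_0)\leq(1-c)\abs{\re\mu_-(\xi_0)}+C\abs{\im\xi_0}.
\end{equation}

We claim that the upper bound in Lemma~\ref{lem:levi} holds with $n=\re\zeta_\pm+Se_d$. Let $y=y_\nu+t_\nu x$ and $\lambda=\lambda_\nu t(y)/t_\nu=\lambda_\nu(1+x_d+o(1))$. The Cauchy data of $u_\pm$ at $\Phi(y)$ are $e^{\lambda_\nu\zeta_\pm\cdot x}e^{\I\lambda\xi\cdot v}g(v)$, where $\abs g\leq e^{o(\lambda)}$ on every fixed polydisc of radius $R$. Use \eqref{eq:taylor} at $\lambda\xi$. For $\abs\alpha\leq\delta\lambda$, Cauchy's estimate with radius $\delta\lambda$ gives
\[
\abs{\partial^\alpha F_y(\lambda\xi)}\leq e^{\lambda(S(\xi)+C\delta+o(1))}.
\]
The remaining terms sum to at most $(C/R)^{\delta\lambda}e^{C\lambda}$, which is bounded for large $R$. Letting $\delta\to0$ proves the claim.

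Provided that $n(\xi_0)\neq0$, Lemma~\ref{lem:levi} now gives $\eta$ with $a\eta\cdot\eta=0$ and
\begin{equation}\label{eq:contact}
\re\eta=\bigl(-\im\xi_0,\ \re\mu_\pm(\xi_0)+S(\xi_0)\bigr),\qquad\I(a\eta)'+(a\eta)_d\bigl(\nabla\mu_\pm+2\partial_\xi S\bigr)(\xi_0)=0 .
\end{equation}

\emph{Step 3: behavior near real frequencies.} Write $\rho=\rho_-(\re\xi)$ and $\theta=\abs{\im\xi}/\rho$. For large $M$, let $\kappa_M\geq0$ be the maximum of $h/\rho-M\theta^2$ over $\theta\leq1$. It is attained at a point $\xi_M$ with $\rho=1$ and $\theta=\theta_M$. The numbers $\kappa_M$ decrease to some $\kappa\geq0$, and
\begin{equation}\label{eq:kappa}
\kappa_M-\kappa_{2M}\leq M\theta_M^2\leq2(\kappa_{M/2}-\kappa_M)\to0 .
\end{equation}
We claim that $\kappa_M=o(1/M)$, and may assume that every $\kappa_M$ is positive. Step~2 applies at $\xi_M$ to $S=\kappa_M\rho+M\abs{\im\xi}^2/\rho$, for which
\[
2\partial_\xi S(\xi_M)=(\kappa_M-M\theta_M^2)\nabla\rho_-(\re\xi_M)-2\I M\im\xi_M .
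\]
Take any subsequence along which the sign is fixed and $\xi_M$ tends to a real $\xi$. For the negative sign, \eqref{eq:minus} gives $\kappa<1$. In either case, $\re\eta_d$ in \eqref{eq:contact} stays away from zero and has the chosen sign. The vectors $\eta$ are bounded by ellipticity, so a subsequence converges to $\zeta_\pm(\widetilde\xi)$ with $\widetilde\xi\neq0$ real.

Differentiating $a\zeta_\pm\cdot\zeta_\pm=0$ gives $\I(a\zeta_\pm)'=-(a\zeta_\pm)_d\nabla\mu_\pm$. Hence \eqref{eq:simple} and \eqref{eq:contact} imply
\begin{equation}\label{eq:limit}
\kappa\nabla\rho_-(\xi)-2\I\lim M\im\xi_M=\nabla\mu_\pm(\widetilde\xi)-\nabla\mu_\pm(\xi).
\end{equation}
For the positive sign, the real part reads $\nabla\rho_+(\widetilde\xi)=\nabla\rho_+(\xi)+\kappa\nabla\rho_-(\xi)$, and we take the dot product with $\xi$. For the negative sign, it reads $\nabla\rho_-(\widetilde\xi)=(1-\kappa)\nabla\rho_-(\xi)$, and we take the dot product with $\widetilde\xi$. In both cases Lemma~\ref{lem:convex} shows that $\kappa=0$ and that $\widetilde\xi$ is a positive multiple of $\xi$.

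The right-hand side of \eqref{eq:limit} therefore vanishes, and $M\theta_M\to0$. Summing the first inequality in \eqref{eq:kappa} over $M,2M,4M,\dots$ proves the claim. Taking $M=\epsilon/\theta$ in $h/\rho\leq\kappa_M+M\theta^2$, we conclude that $h/\rho=o(\theta)$ as $\theta\to0$, and that $h=0$ on $\R^{d-1}$.

\emph{Step 4: conclusion.} Let $\xi_1,\xi_2$ be real. The function $s\mapsto h(s\xi_2)$ is subharmonic and homogeneous of degree one on $\C$, and hence convex. Thus
\[
2\theta\,h(\pm\I\xi_2)\leq h((1\pm\I\theta)\xi_2)+h((-1\pm\I\theta)\xi_2)=o(\theta),
\]
so $h$ vanishes on $\C\xi_2$. By upper semicontinuity, $h(\xi_1+s\xi_2)=o(\abs s)$ as $\abs s\to\infty$. This subharmonic function vanishes for real $s$, so it vanishes identically by the Phragm\'en--Lindel\"of principle.
\end{proof}

\section{An estimate for densities on spheres}\label{sec:estimate}

Let $\Sp$ be the unit sphere of $\R^d$. Let $N$ act as multiplication by $l$ on spherical harmonics of degree $l$, and put $\mathcal N=N+1$. Let $B_af$ be the trace of $\partial_a$ applied to the harmonic extension of $f$, and define $b_a=(d+2N)^{-1/2}B_a$. These operators commute, lower the degree by one, and satisfy
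\begin{equation}\label{eq:ladder}
\sum_ab_a^2=0,\qquad\sum_ab_a^*b_a=N,\qquad[b_a,b_c^*]=\delta_{ac}-(N+\tfrac d2-1)^{-1}b_a^*b_c .
\end{equation}
Indeed, $b_a$ is unitarily equivalent to $\partial_a$ on harmonic polynomials with the Fischer inner product. In that model, $b_c^*f=v_cf-\abs v^2\partial_cf/(2l+d-2)$ in degree $l$.

For $g\in\C^d$ we write $b(g)=\sum g_ab_a$ and $b^*(g)=\sum g_ab_a^*$. If $U_1,\dots,U_d$ have degree $l$, then \eqref{eq:ladder} and the Cauchy--Schwarz inequality give
\[
H(U):=\sum_{a,c}\inner{[b_a,b_c^*]U_a,U_c}=\sum_a\norm{U_a}^2-\frac{1}{l+\frac d2-1}\sum_{a,c}\inner{b_cU_a,b_aU_c}\geq0 .
\]

\begin{lemma}\label{lem:hankel}
Let $f,g\in\C^d$ be unit vectors and let $\varphi$ have degree $l$. With $C$ depending only on $d$,
\[
\abs{g\cdot g}^2\norm\varphi^2\leq CH(\overline g\varphi),\qquad\abs{g\cdot f}^2\norm\varphi^2\leq CH(\overline g\varphi)+\frac{C}{l+1}\norm{b^*(f)\varphi}^2 .
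\]
\end{lemma}
\begin{proof}
Let $\norm\varphi=1$ and $H=H(\overline g\varphi)=1-\norm{b(g)\varphi}^2/(l+\frac d2-1)$. If $l\leq1$, then $H\geq1-2/d>0$. We may thus assume that $l\geq2$ and that $H$ is small. Complete $g$ to a unitary basis $g,g_2,\dots,g_d$. By \eqref{eq:ladder}, $\sum_{i\geq2}\norm{b(g_i)\varphi}^2\leq lH$. Consequently $\norm{b(g)\varphi}\geq c\sqrt l$ and $\norm{b(g)^2\varphi}\geq cl$. Expanding $\sum b_a^2\varphi=0$ and $b(\overline f)\varphi$ in this basis gives
\[
\abs{g\cdot g}\,\norm{b(g)^2\varphi}\leq Cl\sqrt H,\qquad\abs{g\cdot f}\,\norm{b(g)\varphi}\leq\norm{b(\overline f)\varphi}+C\sqrt{lH}.
\]
Finally, $\norm{b(\overline f)\varphi}\leq\norm{b^*(f)\varphi}$ because $H(\overline f\varphi)\geq0$.
\end{proof}

We now consider functions $\varphi(x,v)$ of $x$ in a bounded subset of $\R^d$ and $v\in\Sp$. Let $r$ and $\tau$ be positive functions of $x_d$ such that
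\begin{equation}\label{eq:weights}
r'=\tau r,\qquad r\tau^2\leq1,\qquad K\tau\leq-\tau'\leq\kappa\tau^2,\qquad\abs{\tau^{(j)}}\leq C_j\tau^{j+1}.
\end{equation}
Here $\kappa$ is small and $K\geq1$ is large. In particular $\tau\geq K/\kappa$.

For a weight $w$ that is a product of powers of $r$ and $\tau$, let $\Op(n,j;w)$ be the class of operators
\[
\sum_{\abs\alpha\leq j}w\,\tau^{j-\abs\alpha}E_\alpha(x)\,\partial_x^\alpha .
\]
Here $\tau^{-\abs\beta}\partial_x^\beta E_\alpha$ is required to be bounded in the pseudodifferential operators of order $n+j-\abs\alpha$ on $\Sp$. For the operators in the next proposition, $\abs\beta\leq4$ suffices. The orders $n$ and $j$ add under composition, and $\Op(n+1,j-1;\tau w)\subset\Op(n,j;w)$. A commutator either loses an order on $\Sp$ or replaces a derivative in $x$ by a factor $\tau$. Hence
\begin{equation}\label{eq:calculus}
[\Op(n,j;w),\Op(n',j';w')]\subset\Op(n+n'-1,j+j';ww').
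\end{equation}

Let $f^1,\dots,f^d$ be regular $\C^d$-valued functions of $x$. We assume that
\begin{equation}\label{eq:nondeg}
\abs{g\cdot g}+\abs{\re\eta}\,\abs{g\cdot f^d}\geq c\quad\text{for }g=\sum_j\eta_jf^j,\text{ whenever }\abs\eta=1\text{ and }\re\eta\in\R e_d .
\end{equation}
Let $m(l)$ be an increasing symbol of order $\frac12$ that is comparable to $(1+l)^{1/2}$. Put
\[
\nabla_j=\partial_j+\delta_{jd}\tau\mathcal N,\qquad\beta_j=b^*(f^j),\qquad X=\sum_j\beta_j\,m(N)\nabla_j .
\]

\begin{proposition}\label{prop:estimate}
Let $\mathcal P=X+Q+\Pi$ with $Q\in\Op(2,0;1)$ and $\Pi\in\Op(0,2;r)$. Assume that the part of $\Pi$ of second order in $x$ is $rA:\nabla_x^2$, where $A$ is regular and $\re A\geq cI$. If $\kappa$ is small and $K$ is large, depending only on the bounds above, then
\[
\mathcal E(\varphi):=\norm{\tau^{-1/2}\mathcal N^{1/2}\partial_x\varphi}^2+\norm{\tau^{1/2}\mathcal N^{3/2}\varphi}^2\leq C\norm{\mathcal P\varphi}^2
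\]
for all compactly supported $\varphi$ that are regular in $x$ and smooth in $v$.
\end{proposition}
\begin{proof}
Let $X'=m(N)\sum_j\beta_j^*\nabla_j^*$, so that $X^*-X'\in\Op(1,0;\tau)$. We first prove that
\begin{equation}\label{eq:transport}
\norm{X\varphi}^2-\norm{X'\varphi}^2\geq(cK-C)\,\mathcal E(\varphi).
\end{equation}
By orthogonality we may assume that $\varphi$ has a fixed degree $l$. The only non-zero commutator $[\nabla_i^*,\nabla_j]$ is $[\nabla_d^*,\nabla_d]=-2\tau'\mathcal N$. Two integrations by parts give
\begin{equation}\label{eq:identity}
\Bigl\lVert\sum_j\beta_j\nabla_j\varphi\Bigr\rVert^2-\Bigl\lVert\sum_j\beta_j^*\nabla_j^*\varphi\Bigr\rVert^2=\int\Bigl(H(U)-2\tau'(l+1)\norm{\beta_d\varphi}_{\Sp}^2\Bigr)\di x+O\Bigl(\frac{\mathcal E(\varphi)}{l+1}\Bigr),
\end{equation}
where $U=\sum_j\overline{f^j}\,\nabla_j^*\varphi$. The error consists of the terms in which a derivative falls on some $f^j$. Since $H\geq0$ and $K/\tau\leq1$, the integral is at least
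\begin{equation}\label{eq:gain}
K\int\tau^{-1}\Bigl(H(U)+\tau^2(l+1)\norm{\beta_d\varphi}_{\Sp}^2\Bigr)\di x .
\end{equation}

If $\tau$ and the $f^j$ are frozen, the Fourier transform in $x$ turns $U$ into $\overline g\widehat\varphi$, with $g$ as in \eqref{eq:nondeg} and $\eta=\I\xi+\tau(l+1)e_d$. By Lemma~\ref{lem:hankel} and \eqref{eq:nondeg}, the bracket in \eqref{eq:gain} then dominates $c\abs\eta^2\norm{\widehat\varphi}_{\Sp}^2$.

To remove the freezing, use a quadratic partition of unity at the scale $\kappa^{-1/2}/\tau$. On each piece, $\log\tau$ and the $f^j$ vary by $O(\kappa^{1/2})$, and the gradients of the cutoffs are $O(\kappa^{1/2}\tau)$. For small $\kappa$ the errors are absorbed, and \eqref{eq:gain} is at least $cK\mathcal E(\varphi)/(l+1)$. Multiplying \eqref{eq:identity} by $m(l)^2$, and using that $m$ increases, proves \eqref{eq:transport}.

Next let $R=Q+\Pi$. Expanding the squares gives
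\[
\norm{\mathcal P\varphi}^2-\norm{(X'+R^*)\varphi}^2=\norm{X\varphi}^2-\norm{X'\varphi}^2+\re\inner{\mathcal C\varphi,\varphi},
\]
where $\mathcal C=[R^*,R]+2[X^*,R]+2R(X^*-X')$. By \eqref{eq:calculus},
\begin{gather*}
[X^*,Q]\in\Op(2,1;1),\qquad[Q^*,Q]\in\Op(3,0;1),\qquad[Q^*,\Pi]\in\Op(1,2;r),\\
Q(X^*-X')\in\Op(3,0;\tau),\qquad\Pi(X^*-X')\in\Op(1,2;r\tau).
\end{gather*}
The leading coefficients of $\Pi$ commute with all operators on $\Sp$. Therefore $[X^*,\Pi]\in\Op(1,2;r\tau)$. For the same reason, $[\Pi^*,\Pi]$ belongs to $\Op(1,2;r^2\tau^2)$, apart from terms $\partial_x^3$ with scalar coefficients of size $r^2\tau$.

As $r\tau^2\leq1$, all these classes lie in $\Op(1,2;\tau^{-1})$, whose quadratic forms are bounded by $C\mathcal E$. For the third-order terms, we use the elliptic estimate for $A:\nabla_x^2$ and the equation to get
\[
\norm{\tau^{-1/2}r\mathcal N^{-1/2}\partial_x^2\varphi}\leq C\bigl(\norm{\mathcal P\varphi}+\mathcal E^{1/2}\bigr).
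\]
After one integration by parts, these terms contribute at most $C\mathcal E^{1/2}(\norm{\mathcal P\varphi}+\mathcal E^{1/2})$. Altogether $(cK-C)\mathcal E\leq C\norm{\mathcal P\varphi}^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:localproof}

\subsection*{The defect}
Define $\Psi=(Tw_1,\dots,Tw_d)$. It equals $\Phi$ in $B$, so $\D\Psi(0)=I$. Define a function $\gamma$ and a symmetric matrix field $\Theta$ by
\[
\D\Psi\,A\,\D\Psi^\T=\gamma\,A_0\circ\Psi+\Theta,\qquad\tr\bigl((A_0\circ\Psi)^{-1}\Theta\bigr)=0 .
\]
Then $\Theta=0$ in $B$. It suffices to prove that $\Theta=0$ near $0$. In that case $A=\widetilde\gamma\,\Psi^*A_0$ for a scalar $\widetilde\gamma$. The components of $\Psi$ solve both equations, so $\nabla\widetilde\gamma=0$, and $\widetilde\gamma=1$ in $B$.

Since $L_A\Psi=0$, every holomorphic $A_0$-solution $u$ satisfies
\begin{equation}\label{eq:defect}
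L_A(Tu-u\circ\Psi)=-\Theta:(\nabla^2u)\circ\Psi .
\end{equation}
Choose finitely many solutions $u^i=O(\abs w^2)$ whose Hessians at $0$ span the symmetric $H$ with $a:H=0$. Put $V^i=Tu^i-u^i\circ\Psi$. By \eqref{eq:defect} and the trace condition, the entries of $\Theta$ are linear combinations of the $L_AV^i$ with regular coefficients.

We dilate by a small $\epsilon$, to be fixed last. That is, we pass to $A(\epsilon x)$, $A_0(\epsilon w)$, $\Psi(\epsilon x)/\epsilon$, and $u^i(\epsilon w)/\epsilon^2$. On bounded sets all regular norms stay bounded as $\epsilon\to0$, while $A_0\to a$, and $\Theta\to0$ in $C^4$. We then take $x_d+\abs{x'}^2$ as the new last coordinate and denote it by $t=x_d$. Near $0$, the ball $B$ now contains $\{t<\abs{x'}^2/2\}$.

From now on, $u$ ranges over the $A_0$-solutions that are holomorphic in a fixed large ball. By Proposition~\ref{prop:thin}, for each $\varrho>0$ and all sufficiently small $\epsilon$,
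\begin{equation}\label{eq:start}
\abs{Tu(x)}\leq C_\varrho\sup_{\abs{w-\Psi(x)}\leq\varrho}\abs{u(w)},\qquad\abs x\leq1,
\end{equation}
where $C_\varrho$ does not depend on $\epsilon$.

\subsection*{Tilted spheres}
Choose a regular, nearly constant matrix $e(x)$ with $ee^\T=A_0\circ\Psi$, and put
\[
u_{x,\varrho}(v)=u\bigl(\Psi(x)+\varrho\,e(x)v\bigr),\qquad v\in\Sp .
\]
For real $\abs v\leq1$, the right-hand side solves an equation whose coefficients differ from those of the Laplacian by $O(\epsilon\varrho)$. By analytic regularity, solutions of this equation extend holomorphically to a neighborhood of each compact subset of the open ball, with uniform bounds. By Runge approximation from a large real ball, followed by analytic regularity there, the traces $u_{x,\varrho}$ are dense in $C^\infty(\Sp)$.

Let $\mathcal D_a(x,\varrho)$ map Dirichlet data on $\Sp$ to the trace of $\partial_{v_a}$ of the solution. This is a first-order pseudodifferential operator, and it depends holomorphically on $\varrho$ in a large disc. Thus
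\[
\mathcal D_a=B_a+\sum_{j\geq1}\varrho^j\mathcal D_a^{(j)},
\]
where the seminorms of $\mathcal D_a^{(j)}$ are $O((C\epsilon)^j)$. The Neumann series for the Dirichlet problem shows that $\mathcal D_a^{(j)}$ changes the degree by at most $3j+1$. Indeed, a Taylor term of order $i\geq1$ in the equation changes it by at most $i+2$, and the Green operator of the ball preserves it.

Fix a small $\delta>0$, depending only on $d$, and define
\[
W_J=\exp\Bigl(\frac{\delta N}{1+N/J}\Bigr),\qquad1\leq J\leq\infty .
\]
The part of an operator that changes the degree by exactly $n$ is obtained by averaging its conjugates under $e^{\I\theta N}$. By Egorov's theorem, this part is pseudodifferential with seminorms of the same size; compare \cite{Wei}. Conjugation by $W_J^{\pm1}$ multiplies it by a symbol of order zero in $N$, with seminorms $O((1+\abs n)^Ce^{\delta\abs n})$. Hence $\mathcal D_a-B_a$ and its transpose remain first-order operators of size $O(\epsilon\varrho)$ after this conjugation, uniformly in $J$. The same holds for smaller $\delta$.

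In particular, $\partial_su_{x,e^s\varrho}=(N+O(\epsilon))u_{x,e^s\varrho}$, where the error has order one. Differentiate $\norm{e^{-b(s)N}u_{x,e^s\varrho}}^2$ for $b(s)=\delta+s/2$ and for $b(s)=\delta+2s$. Gronwall's inequality gives
\begin{equation}\label{eq:radii}
c\,\norm{u_{x,e^{-2\delta}\varrho}}_{\Sp}\leq\norm{e^{-\delta N}u_{x,\varrho}}_{\Sp}\leq C\norm{u_{x,e^{-\delta/2}\varrho}}_{\Sp}.
\end{equation}

Let $r_*(x_0)$ be the infimum of the $\varrho$ for which $\norm{Tu}_{L^2(O)}\leq C\norm{u_{x_0,\varrho}}_{\Sp}$ holds for all $u$, with some $C$ and some neighborhood $O$ of $x_0$. If a smooth radius function satisfies $r>r_*$, then
\begin{equation}\label{eq:density}
Tu(x)-u(\Psi(x))=\int_{\Sp}\varphi(x,v)\,u_{x,r(x)}(v)\,\di v
\end{equation}
for a unique density $\varphi$, which is regular in $x$ and smooth in $v$. To see this, take $r_*(x_0)<\varrho<r(x_0)$. For $x$ near $x_0$, analytic regularity shows that $u_{x,r(x)}\mapsto u_{x_0,\varrho}$ is a smoothing operator that depends regularly on $x$. Interior estimates for $Tu$ do the rest. The density vanishes for $t<\abs{x'}^2/2$.

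\subsection*{The equation for the density}
Assume that $r$ satisfies \eqref{eq:weights} and
\begin{equation}\label{eq:boot}
r>r_*,\qquad\abs{\partial^\alpha\Theta}\leq r^2\quad(\abs\alpha\leq4).
\end{equation}
Let $F=e^{-1}\D\Psi$, with columns $F_j$. By the chain rule, $\partial_j(u_{x,r(x)})=M_ju_{x,r(x)}$, where
\[
M_j=\bigl(r^{-1}F_j+e^{-1}(\partial_je)v+\delta_{jd}\tau v\bigr)\cdot\mathcal D .
\]
Applying $\partial_j$ to \eqref{eq:density} thus replaces $\varphi$ by $(\partial_j+M_j^\T)\varphi$. Since $\sum v_aB_a=N$, the corresponding operator on $\psi=r^{-1}W_J\varphi$, for $J<\infty$, is
\[
D_j=\nabla_j+r^{-1}Y_j+E_j,\qquad Y_j=b^*(F_j)\,m(N),\qquad E_j\in\Op(1,0;1).
\]
Here $m(l)=(d+2l)^{1/2}W_J(l+1)/W_J(l)$, which is increasing when $\delta$ is small.

We claim that $\mathcal P=r\sum D_iA^{ij}D_j$ satisfies the assumptions of Proposition~\ref{prop:estimate} with $f^j=2\sum_iA^{ij}F_i$, uniformly in $J$ and $\epsilon$. Two terms in the expansion need attention.
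\begin{itemize}
\item We have $FAF^\T=\gamma I+e^{-1}\Theta e^{-\T}$ and $\sum_a(b_a^*m(N))^2=0$. By \eqref{eq:boot}, it follows that $r^{-1}\sum A^{ij}Y_iY_j\in\Op(2,0;1)$.
\item In $r[\nabla_i,r^{-1}A^{ij}Y_j]$, the derivative of $r^{-1}$ cancels the commutator with $\tau\mathcal N$. What remains lies in $\Op(2,0;1)$.
\end{itemize}
The products of $Y_i$ with $E_j$ also lie in $\Op(2,0;1)$. The terms without any $Y_j$ form $\Pi$, and the rest is $X$. Finally, $f^i\cdot f^j=4\gamma A^{ij}+O(\abs\Theta)$, so \eqref{eq:nondeg} follows from \eqref{eq:simple}. We now fix $\kappa<\frac12$ and $K$ as in Proposition~\ref{prop:estimate}.

By \eqref{eq:defect}, $\mathcal P\psi$ is $W_J$ applied to the density of $u\mapsto-\Theta:\nabla^2u(\Psi(x))$. Interior estimates and the first inequality in \eqref{eq:radii} give
\begin{equation}\label{eq:source}
\norm{\mathcal P\psi(x)}_{\Sp}\leq Cr^{-2}\abs\Theta\leq C .
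\end{equation}

\subsection*{Shrinking the spheres}
Fix a small $t_0\leq1/(4K)$, and let $\mathcal K=\{\abs{x'}\leq3\sqrt{t_0},\ -t_0\leq t\leq3t_0\}$. For $0<\eta\leq t_0$, put $s=t-t_0$ and
\[
\frac1\tau=\frac\kappa2\Bigl(s+\sqrt{s^2+\eta^2}\Bigr),\qquad r(t)=(\kappa t_0)^2\exp\Bigl(-\int_t^{3t_0}\tau\Bigr).
\]
Then $-\tau'=\tau/\sqrt{s^2+\eta^2}$, and $r\tau^2$ is increasing in $t$. It follows that \eqref{eq:weights} holds on $\mathcal K$, uniformly in $\eta$. There is $r_0>0$ such that $r\geq r_0$ whenever $t\geq2t_0$ or $\eta=t_0$. For $t<t_0$ we have $r\to0$ as $\eta\to0$.

For small $\epsilon$, condition \eqref{eq:boot} holds on $\mathcal K$ for $\eta=t_0$. Indeed, \eqref{eq:start} with $\varrho\ll r_0$ gives $r_*\leq r_0/2$.

Suppose that \eqref{eq:boot} holds for some $\eta$. Let $\chi(t)$ equal $1$ near $t\leq2t_0$ and vanish near $3t_0$. Then $\chi\psi$ is compactly supported in the interior of $\mathcal K$. By \eqref{eq:start}, \eqref{eq:radii}, and interior estimates for $Tu$, the commutator $[\mathcal P,\chi]\psi$ is bounded independently of $\epsilon$, $\eta$, and $J$. Apply Proposition~\ref{prop:estimate} with \eqref{eq:source}, and let $J\to\infty$. We obtain
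\begin{equation}\label{eq:key}
\norm{\chi\,r^{-1}e^{\delta N}\varphi}_{L^2(\mathcal K\times\Sp)}\leq C,
\end{equation}
with $C$ independent of $\epsilon$ and $\eta$. This improves both parts of \eqref{eq:boot}.

First, \eqref{eq:key} and the second inequality in \eqref{eq:radii} give $r_*\leq e^{-\delta/2}r$ for $t\leq2t_0$. For larger $t$ this is already known.

Second, the left-hand side of \eqref{eq:density} vanishes for affine $u$, by the definition of $\Psi$. Subtracting the affine Taylor polynomial of $u^i$ at $\Psi(x)$ gives $\abs{V^i(x)}\leq Cr^2\norm{\varphi(x)}_{\Sp}$. Since $r$ increases with $t$,
\[
\norm{V^i}_{L^2(\mathcal K\cap\{t\leq t_1\})}\leq Cr(t_1)^3,\qquad0\leq t_1\leq2t_0 .
\]
These boxes have uniform geometry, and the $V^i$ have bounded regular norms. As $k$ is large, interpolation bounds their $C^6$-norms on the same boxes by $Cr(t_1)^{5/2}$. Thus $\abs{\partial^\alpha\Theta}\leq C_1r^{5/2}$ for $t\leq2t_0$ and $\abs\alpha\leq4$, with $C_1$ independent of $\epsilon$ and $\eta$. Choose $r_1\leq r_0$ with $C_1r_1^{1/2}\leq\frac12$, and fix $\epsilon$ so small that $\norm\Theta_{C^4(\mathcal K)}\leq r_1^2/2$. Considering $r<r_1$ and $r\geq r_1$ separately, we get $\abs{\partial^\alpha\Theta}\leq r^2/2$ on $\mathcal K$.

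The radius depends continuously on $\eta$, and both improvements are uniform. Hence \eqref{eq:boot} holds for all $\eta\in(0,t_0]$. Letting $\eta\to0$ shows that $\Theta=0$ on $\mathcal K\cap\{t<t_0\}$, which is a neighborhood of $0$. \qed

\section{Holomorphic extension and matched points}\label{sec:matched}

We now prepare the global use of Theorem~\ref{thm:local}. Let $\Omega'\Subset\Omega$, $\mathcal Y=(-Y,Y)^d$, and $\mathcal V=\Omega'+\I\mathcal Y$. At a point where $\det\re\D\Phi>0$, the \emph{slope} of a map $\Phi$ is the norm of $\im\D\Phi\,(\re\D\Phi)^{-1}$.

\begin{lemma}\label{lem:extend}
Let $A_0\in\Ad$ be holomorphic in $\Omega+\I\mathcal Y$, with $\abs{A_0}\leq M$ and $\re A_0\geq I/M$ there. There is $c_0>0$, depending only on $M$, $\Omega$, and $\Omega'$, such that the following hold if $Y\leq c_0$.
\begin{enumerate}[\rm(i)]
\item Each $u_f^{A_0}$ extends holomorphically to $\mathcal V$.
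\item $G^{A_0}$ extends holomorphically to $\{(w,z)\in\mathcal V^2\mid\abs{\im(w-z)}<c_0\abs{\re(w-z)}\}$.
\item If $\Phi$ is regular, $\Phi(x_0)\in\mathcal V$, and the slope at $x_0$ is less than $c_0$, then $G^{A_0}(\Phi(x),\Phi(y))$ is a fundamental solution for $\Phi^*A_0$ near $x_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X\colon\Omega\to\C^d$ be compactly supported and small in $C^1$, with $\im X\in\mathcal Y$. Then $A_X=(\id+X)^*A_0$ is coercive. Along complex linear families of such $X$, both $u_f^{A_X}$ and $G^{A_X}$ depend holomorphically on the parameters. For real $X$, they are the compositions of $u_f^{A_0}$ and $G^{A_0}$ with $\id+X$.

Let $0\leq\chi\leq1$ be a cutoff equal to $1$ near $\overline{\Omega'}$. The family $X=\chi\alpha$, with $\alpha\in\C^d$, proves (i). For (ii), take $X=\chi\alpha+\chi_1(\beta-\alpha)$, where $\chi_1$ is a cutoff around $y$ at scale $c\abs{x-y}$. Then $G^{A_X}(x,y)$ continues $G^{A_0}(x+\alpha,y+\beta)$. These continuations agree by the identity theorem.

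For (iii), a real change of variables reduces to $\Phi=\id+\I X$ with $X$ real. Extend $X$ from a neighborhood of $x_0$ as $\chi X(x_0)+\chi_2(X-X(x_0))$, with $\chi_2$ supported very near $x_0$. For $x\neq y$ near $x_0$, the identity $G^{A_{sX}}(x,y)=G^{A_0}(x+sX(x),y+sX(y))$ continues from small real $s$ to $s=\I$.
\end{proof}

Keep these assumptions, with $\Omega'=\Omega_{\delta/4}$. Let $A\in\Ad^k$ equal $A_0$ outside $\Omega_\delta$, with $\Lambda(A)=\Lambda(A_0)$. For currents $f_1,\dots,f_m$, write $U_0=(u_{f_j}^{A_0})_j$ and $U=(u_{f_j}^A)_j$. We assume that $U_0$ is an embedding of $\mathcal V$.

\begin{definition}
A point $x_0\in\Omega'$ is \emph{matched} if there is a regular map $\Phi$ from a neighborhood of $x_0$ into $\mathcal V$, of slope less than $c_0$, such that
\[
U=U_0\circ\Phi,\qquad A=\Phi^*A_0,\qquad G^A(x,y)=G^{A_0}(\Phi(x),\Phi(y)).
\]
\end{definition}

The first identity determines $\Phi$, so there is a single map $\Phi$ on the open set of matched points. By Lemma~\ref{lem:collar}, the points outside $\overline{\Omega_\delta}$ are matched, with $\Phi=\id$.

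\begin{lemma}\label{lem:ball}
Let $B\Subset\Omega'$ be an open ball of matched points. If $\Phi(B)\Subset\mathcal V$ and the slope is at most $c_0/2$ in $B$, then every point of $\overline B$ is matched.
\end{lemma}
\begin{proof}
Let $p\in\partial B$. Since $U_0$ is injective, $\Phi$ has a limit at $p$. If $\pi$ is a holomorphic left inverse of $U_0$ near this limit, then $\pi\circ U$ extends $\Phi$ regularly across $p$. By \eqref{eq:chain}, $\D\Phi(p)$ is invertible. The slope bound then shows that $\re\D\Phi(p)$ is invertible too.

Lemma~\ref{lem:extend} provides the fundamental solution $\widetilde G=G^{A_0}(\Phi,\Phi)$ in a small ball $V$ about $p$. On $(B\cap V)^2$, the difference $G^A-\widetilde G$ is an $A$-solution in each variable and vanishes near the diagonal. It is therefore zero. Theorem~\ref{thm:local} gives $A=\Psi^*A_0$ near $p$. By the UCP, $U=U_0\circ\Psi$, so $\Psi=\Phi$. A last application of the UCP gives $G^A=\widetilde G$ near $(p,p)$.
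\end{proof}

\section{Proof of Theorems~\ref{thm:counter} and~\ref{thm:class}}\label{sec:class}

\subsection*{Theorem~\ref{thm:counter}}
Put $\Phi_s=\id+\re X+s\im X$ and $A_s=\Phi_s^*A_0$ for $\abs s<2$. If $X$ is small, then $A_s\in\Ad$, and $\Lambda(A_s)$ is holomorphic in $s$. It equals $\Lambda(A_0)$ for real $s$, and thus also for $s=\I$.

Take $\delta$ with $\overline D\subset\Omega_\delta$, and an embedding $U_0=(u_{f_j}^{A_0})_j$ of $\overline{\Omega_\delta}$. It extends holomorphically to a complex neighborhood $\mathcal W$ of $\overline D$. If $\mathcal W$ is small, then $U_0$ is injective on $\overline{\Omega_\delta}\cup\mathcal W$. For small $X$, continuation in $s$ gives $(u_{f_j}^A)_j=U_0\circ(\id+X)$.

Suppose that $A=\Psi^*A_0$ for a diffeomorphism $\Psi$ fixing $\Gamma$. Then $u_f^A=u_f^{A_0}\circ\Psi$ for all $f$. The potentials separate points, so $\Psi=\id$ outside $\Omega_\delta$ by Lemma~\ref{lem:collar}. Injectivity of $U_0$ now gives $\Psi=\id+X$, so $X$ is real. \qed

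\subsection*{Theorem~\ref{thm:class}(ii)}
Choose the currents, and then a small $Y$, such that $U_0$ embeds a neighborhood of $\overline{\mathcal V}$. As $A\to A_0$ in $C^1$, we have $U\to U_0$ in $C^1(\overline{\Omega'})$. Hence $\Phi-\id$ and $\D\Phi-I$ tend to zero uniformly on the matched set. The unmatched points form a compact subset of $\overline{\Omega_\delta}$. If this set were non-empty, a small ball of matched points in $\Omega_{\delta/2}$ would touch it, contradicting Lemma~\ref{lem:ball}. The map $\Phi$ is smooth because $U$ is. \qed

\subsection*{Theorem~\ref{thm:class}(i)}
Suppose that $A=\Phi^*A_0$. For each polynomial $A_0$-solution $u$, the function $u\circ\Phi$ is an $A$-solution with the same Cauchy data. Polynomial solutions are dense among the $H^1(\Omega)$-solutions, since $\R^d\setminus\overline\Omega$ is connected. Thus $\Lambda(A)=\Lambda(A_0)$.

Conversely, let $A$ be invisible and extend it by $A_0$ to $\R^d$. Let $G$ be its decaying fundamental solution, and let
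\[
E(w)=c_d(\det A_0)^{-1/2}(A_0^{-1}w\cdot w)^{1-d/2}
\]
be that of $A_0$. By Lemma~\ref{lem:collar}, there is a vector $\Phi$ of $A$-solutions that equals $\id$ outside $\Omega_\delta$. The same lemma gives $G(x,y)=E(x-y)$ outside $\overline{\Omega_\delta}$.

Consider the open set of points near which $A=\Phi^*A_0$ and $G(x,y)$ is a branch of $E(\Phi(x)-\Phi(y))$. If it is not $\R^d$, a ball inside it touches the complement at a point $p$. By \eqref{eq:chain}, $\D\Phi(p)$ is invertible, and $\widetilde A=\Phi^*A_0$ is elliptic near $p$. Hence $A_0^{-1}w\cdot w\neq0$ for $w=\Phi(x)-\Phi(y)$, when $x\neq y$ are near $p$. This set of pairs is simply connected as $d\geq3$, so the branch extends to it.

The extension solves the equation for $\widetilde A$ in each variable. By \eqref{eq:chain}, its leading singularity is
\[
\pm c_d(\det\widetilde A)^{-1/2}\bigl(\widetilde A^{-1}(x-y)\cdot(x-y)\bigr)^{1-d/2},
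\]
and the sign is positive by continuity. It is therefore a fundamental solution, and Theorem~\ref{thm:local} applies. The UCP gives $\Psi=\Phi$ and the equality of the fundamental solutions near $p$, which is a contradiction. \qed

\section{Proof of Theorem~\ref{thm:generic}}\label{sec:generic}

Fix a dense sequence $(f_j)$ of currents. For a large integer $M$, put $\delta=1/M$ and
\[
\mathcal B_M=\{\,A\in\Ad^k\mid\norm A_{C^{k,1}}\leq M,\ \re A\geq I/M,\ \im A\geq I/M\,\}.
\]
This set is compact in $C^k$. Let $\mathcal F_{M,n}$ consist of the $A_0\in\Ad$ for which there are $A\in\mathcal B_M$ and $x\in\overline{\Omega_\delta}$ such that $A=A_0$ outside $\Omega_\delta$, $\Lambda(A)=\Lambda(A_0)$, and
\begin{equation}\label{eq:bad}
\max_{j\leq n}\abs{u_{f_j}^A(x)-u_{f_j}^{A_0}(y)}\geq1/n\quad\text{for all }y\in\overline{\Omega_\delta}.
\end{equation}
By compactness, $\mathcal F_{M,n}$ is closed. We define $\mathcal G=\Ad\setminus\bigcup_{M,n}\mathcal F_{M,n}$.

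\subsection*{Uniqueness on $\mathcal G$}
Let $A\in\Ad$ be an invisible perturbation of $A_0\in\mathcal G$. Choose $M$ such that $A\in\mathcal B_M$ and $A=A_0$ outside $\Omega_\delta$. Letting $n\to\infty$, we find for each $x\in\overline{\Omega_\delta}$ a point $\Phi(x)\in\overline{\Omega_\delta}$ with
\[
u_f^A(x)=u_f^{A_0}(\Phi(x))\quad\text{for all }f .
\]
In the collar this holds with $\Phi=\id$. Both families of potentials provide embeddings of compact sets, so $\Phi$ is a smooth injective immersion. Being the identity near $\partial\Omega$, it is a diffeomorphism.

The coefficients $A$ and $\Phi^*A_0$ have the same potentials. Comparing second-order jets gives $L_A=\gamma L_{\Phi^*A_0}$ for a scalar function $\gamma$. The second-order terms give $A=\gamma\,\Phi^*A_0$, and then the first-order terms give $\nabla\gamma=0$. Hence $\gamma=1$. The converse implication is a change of variables.

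\subsection*{Each $\mathcal F_{M,n}$ has empty interior}
Polynomials are dense in $\Ad$. For a polynomial $P\in\Ad$, consider
\[
A_0=A_{0,\lambda}=\Bigl(1+e^{-\sqrt\lambda}\sum_{j=1}^d\cos(\lambda x_j)\Bigr)P,
\]
which tends to $P$ in $C^\infty$ as $\lambda\to\infty$. We show that $A_0\notin\mathcal F_{M,n}$ for large $\lambda$. Let $A\in\mathcal B_M$ equal $A_0$ outside $\Omega_\delta$, with $\Lambda(A)=\Lambda(A_0)$. All constants below are independent of $A$ and $\lambda$.

Define $Y$ by $e^{-\sqrt\lambda}\cosh(\lambda Y)=\lambda^{-5/2}$. Then $Y\to0$, and $A_0-P\to0$ in $C^2$ on $\Omega+\I\mathcal Y$. By compactness, there is $m\geq n$ such that the potentials for $f_1,\dots,f_m$ embed $\overline{\Omega'}$, uniformly for all coefficients in $\mathcal B_M\cup\{P\}$.

The proof of Lemma~\ref{lem:extend}(i), together with Schauder estimates, shows that $U_0(\cdot+\I\alpha)$ tends to $(u_{f_j}^P)_j$ in $C^2$ near $\overline{\Omega'}$, uniformly for $\alpha\in\mathcal Y$. Thus $U_0$ embeds $\mathcal V$, with uniform bounds on its inverse and its second derivatives. From $U=U_0\circ\Phi$ and \eqref{eq:chain}, we obtain at all matched points
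\begin{equation}\label{eq:apriori}
\abs{\D\Phi}+\abs{\D\Phi^{-1}}+\abs{\D^2\Phi}\leq C .
\end{equation}

Let $B$ be a ball of matched points with radius $\delta/8$ and center in $\overline{\Omega_{\delta/2}}$. We check the assumptions of Lemma~\ref{lem:ball}.

\emph{The slope.} Since $\abs{\im\Phi}\leq CY$, interpolation with \eqref{eq:apriori} gives $\abs{\im\D\Phi}\leq C\sqrt Y$ in $B$. The slope therefore tends to zero.

\emph{The real part.} Let $x\in B$ and $y=\re\Phi(x)$. If $y\notin\Omega_\delta$, then $U(y)=U_0(y)=U(x)+O(Y)$, and hence $\abs{y-x}=O(Y)$. Thus $\re\Phi(B)\Subset\Omega'$.

\emph{The imaginary part.} Let $R_A$ be the scalar curvature of the complex metric $(\det A)^{1/(d-2)}A^{-1}$, defined by the usual formula. The tensor transformation rules are algebraic identities, so they also hold for complex $\Phi$. Hence $R_A=R_{A_0}\circ\Phi$, up to a locally constant root of unity. Since $A\in\mathcal B_M$, estimate \eqref{eq:apriori} gives $\abs{(\nabla R_{A_0})\circ\Phi}\leq C$.

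The metric of $A_0$ is conformal to that of $P$. The formula for a conformal change gives
\[
\partial_jR_{A_0}(w)=q_j(w)\,\lambda^3e^{-\sqrt\lambda}\sin(\lambda w_j)+O(1)\quad\text{on }\mathcal V,
\]
where $\abs{q_j}\geq c$ because $P^{jj}\neq0$. As $\abs{\sin z}\geq\sinh\abs{\im z}$, we conclude that
\[
\lambda^3e^{-\sqrt\lambda}\sinh\bigl(\lambda\abs{\im\Phi_j}\bigr)\leq C .
\]
At $\abs{\im\Phi_j}=Y-1/\lambda$, the left-hand side would be comparable to $\lambda^{1/2}$. Hence $\abs{\im\Phi_j}\leq Y-1/\lambda$ for large $\lambda$, and $\Phi(B)\Subset\mathcal V$.

By Lemma~\ref{lem:ball}, the centers of such balls form a relatively open subset of the connected set $\overline{\Omega_{\delta/2}}$. This subset is also closed, and it contains $\partial\Omega_{\delta/2}$. Therefore every $x\in\overline{\Omega_\delta}$ is matched. As shown above, $\Phi(x)$ is within $O(Y)$ of some $y\in\overline{\Omega_\delta}$. Thus $\abs{U(x)-U_0(y)}\leq CY$, which rules out \eqref{eq:bad} for large $\lambda$.

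By Baire's theorem, $\mathcal G$ is a dense $G_\delta$ subset of $\Ad$. \qed

\end{document}
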